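# The possible return probabilities of groups of exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all rates of decay of the return probability of simple random walk on finitely generated amenable groups of exponential growth. Up to the usual equivalence, they are exactly the functions $\exp(-n^{1/3}-\psi(n))$ with $\psi$ nonnegative, concave and sublinear. Such a function comes from a solvable group if and only if $\psi(n)$ is at most of the order of $n$ divided by an iterated logarithm. We obtain the corresponding complete lists for the invariants of Bendikov and Saloff-Coste that describe the fastest decay under a moment condition or a weak moment condition.

## 1. Introduction

In this paper, $G$ denotes a finitely generated group and $U$ a finite symmetric generating set containing the identity $e$. We write $|x|$ for the word length and $B(r)$ for the ball of radius $r$ around $e$. The group has exponential growth if
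$$v=\lim_{r\to\infty}r^{-1}\log\#B(r)>0 .$$
The $n$th convolution power of a measure $\mu$ is $\mu^{(n)}$, and $\mu_0$ is the uniform probability on $U$. For monotone functions, $f\simeq g$ means that $c_1f(c_2n)\le g(n)\le c_3f(c_4n)$ for some positive constants $c_i$. We let $\log_{[d]}$ be the $d$th iterate of $t\mapsto\log(e+t)$. A function is *tower-bounded* if it is bounded above by some iterate of the exponential function.

### 1.1. The decay of the return probability

By a theorem of Pittet and Saloff-Coste [13], the class of $\Phi_G(n)=\mu_0^{(2n)}(e)$ under $\simeq$ depends only on $G$. The following facts are classical; see [15].

- If $G$ has polynomial growth of degree $D$, then $\Phi_G(n)\simeq n^{-D/2}$.
- If $G$ has exponential growth, then $\Phi_G(n)\le C\exp(-cn^{1/3})$ (Varopoulos).
- One has $\Phi_G(n)\simeq e^{-n}$ exactly when $G$ is nonamenable (Kesten).

Which functions occur as $\Phi_G$? Bendikov and Saloff-Coste [3, Section 1.1] survey the known examples, note that no classification is available, and express doubt that one exists.

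The closest results since then are two realization theorems. Brieussel and Zheng [4] construct groups for which $-\log\Phi_G(n)$ is comparable to $w(n)$, where $n=\int_1^{w(n)}(s/f(s))^2ds$ and both $f(s)$ and $s/f(s)$ are nondecreasing. Erschler and Zheng [8] construct nilpotent-by-cyclic groups for which the logarithm of the Følner function is equivalent to $n+\tau(n)$, with $\tau$ nondecreasing and polynomially bounded. Their examples include solvable groups with $\Phi_G(n)\simeq\exp(-n^\gamma)$ for each $\gamma\in[1/3,1)$.

We give necessary and sufficient conditions, both among all groups of exponential growth and among solvable groups.

### 1.2. Invariants attached to moment conditions

Call $\rho:[0,\infty)\to[1,\infty)$ *admissible* if it is continuous and strictly increasing, if $\rho\ge c\log_{[d]}$ for some $c>0$ and $d$, and if
$$\rho(as)\le Ca^\beta\rho(s),\qquad a\ge1,\ s\ge0, \tag{1.1}$$
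for some $\beta<2$. The three main families studied in [3] are admissible:

- $\rho_\alpha(s)=(1+s)^\alpha$, with $0<\alpha<2$;
- $\exp(c[\log(1+s)]^\alpha)$, with $0<\alpha<1$ and $c>0$;
- $[\log(e+s)]^\alpha$, with $\alpha>0$.

The moment and the weak moment of a measure $\mu$ are
$$\mu(\rho)=\sum_g\rho(|g|)\mu(g),\qquad W(\rho,\mu)=\sup_{s>0}s\,\mu\{g:\rho(|g|)>s\}.$$
Following [3], set
$$\Phi_{G,\rho}(n)=\inf\{\mu^{(2n)}(e):\mu(\rho)\le2\rho(0)\},\qquad
\widetilde\Phi_{G,\rho}(n)=\inf\{\mu^{(2n)}(e):W(\rho,\mu)\le2\rho(0)\},$$
where $\mu$ runs over symmetric probability measures. Their classes under $\simeq$ are invariants of $G$. We also set
$$\theta_\rho(t)=\min_{r\ge0}\{r+t/\rho(r)\}.$$
At infinity, $\theta_\rho(t)$ is comparable to $t^{1/(1+\alpha)}$ for $\rho=\rho_\alpha$, and to $t/(\log t)^\alpha$ for $\rho(s)=[\log(e+s)]^\alpha$.

### 1.3. Main results

Let $\mathcal C$ be the set of continuous concave functions $\psi:[0,\infty)\to[0,\infty)$ with $\psi(0)=0$ and $\psi(t)=o(t)$ at infinity. Let $\mathcal C_{\rm sol}$ consist of those $\psi\in\mathcal C$ such that $\psi(t)=O(t/\log_{[d]}t)$ at infinity for some $d$.

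**Theorem 1.1.** *Let $\Phi$ be a positive nonincreasing function.*

1. *There is an amenable group $G$ of exponential growth with $\Phi_G\simeq\Phi$ if and only if*
$$\Phi(n)\simeq\exp\big(-n^{1/3}-\psi(n)\big) \tag{1.2}$$
*for some $\psi\in\mathcal C$. The group can be chosen (locally finite)-by-cyclic.*
2. *There is a solvable group $G$ with $\Phi_G\simeq\Phi$ if and only if either $\Phi(n)\simeq n^{-D/2}$ for an integer $D\ge0$, or (1.2) holds with $\psi\in\mathcal C_{\rm sol}$.*

Elementary amenable groups have polynomial or exponential growth [5]. Their return probabilities are therefore exactly the functions $n^{-D/2}$ and the functions in part (1).

**Theorem 1.2.** *Let $\rho$ be admissible. As $G$ runs over the amenable groups of exponential growth, the classes of $\Phi_{G,\rho}$ are exactly the classes of*
$$\exp\big(-\theta_\rho(n)-\psi(n)\big),\qquad\psi\in\mathcal C .$$
*As $G$ runs over the solvable groups of exponential growth, they are exactly the classes of these functions with $\psi\in\mathcal C_{\rm sol}$. Both statements also hold for $\widetilde\Phi_{G,\rho}$.*

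The necessity of (1.2) says more than Varopoulos' bound. That bound can in fact be differentiated in time.

**Theorem 1.3.** *Let $G$ have exponential growth, and let $\mu$ be a symmetric probability measure whose support contains $e$ and generates $G$. There is $c>0$ such that, for all large $n$,*
$$\frac{\mu^{(2n+2)}(e)}{\mu^{(2n)}(e)}\le1-cn^{-2/3}.$$

**Example.** Let $a_1=2$, $a_{i+1}=a_i^{10}$ and $\psi(t)=\inf_i\{a_i+t/a_i^2\}$. This function is concave and sublinear, it is at least $t^{1/3}$, and it varies by at most $1$ on each interval $[a_i^{3/2},a_i^2]$. Thus $\exp(-n^{1/4}-\psi(n))$ is log-convex and obeys Varopoulos' bound. Yet it is not the return probability of any group of exponential growth. On the other hand, $\exp(-n^{1/3}-\psi(n))$ is the return probability of a solvable group.

Although the two moment invariants run over the same list, they need not agree on a given group.

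**Theorem 1.4.** *For each $\alpha\in(0,2)$ there is a solvable group $G$ such that $\Phi_{G,\rho_\alpha}\not\simeq\widetilde\Phi_{G,\rho_\alpha}$.*

Groups of intermediate growth are not classified here. For them the problem contains the heat kernel form of Grigorchuk's gap conjecture [9], which we do not resolve.

### 1.4. Methodology

(1) The necessary conditions are proved in Section 2. On a group of exponential growth, a function that is almost invariant under $B(r)$ can be replaced by one of comparable energy whose support is exponentially smaller in $r$. The proof adapts two devices from additive combinatorics (see [14]): intersecting a set with its translates, and iterating a covering as in Ruzsa's arguments. We apply this to the heat kernel. For the moment invariants, almost invariance under the whole ball is the first-order condition of an extremal problem.

(2) Section 3 builds groups containing a chain of finite subgroups of prescribed orders, each of which is an expander with respect to short elements. We use diagonal products in which different lamp generators sit far apart, as in [4], and the factors are periodic, as in [8]. For an irregular $\psi$, the relation $\simeq$ detects a constant factor in the exponent. We must therefore control the logarithms of the orders up to a small additive error. In the solvable case, we must also do so with bounded derived length. We achieve this with iterated extensions of Heisenberg groups, using the random orbit argument of Alon, Lubotzky and Wigderson [1] and Meshulam and Wigderson [11].

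(3) Section 4 computes the invariants of these groups and chooses their parameters by a Legendre transform. As in [3], comparisons of Dirichlet forms are turned into bounds on return probabilities by the von Neumann trace. The facts needed about it are collected in the Appendix.

## 2. Constraints imposed by exponential growth

### 2.1. Continuous time

Let $\|\cdot\|$ be the norm of $\ell^2(G)$, and put $f_g(x)=f(xg)$. For a finite symmetric measure $\mu$, set
$$\Delta_\mu f=\sum_g\mu(g)(f-f_g),\qquad \mathcal E_\mu(f)=\langle\Delta_\mu f,f\rangle=\tfrac12\sum_g\mu(g)\|f-f_g\|^2,$$
$$\mathcal Q_\mu(f)=\mathcal E_\mu(f)/\|f\|^2,\qquad\varphi_\mu(t)=-\log\langle e^{-t\Delta_\mu}\delta_e,\delta_e\rangle .$$

We treat three cases together. In each, $\mathcal S$ is a convex set of symmetric probability measures.

- **Case (0):** $\mathcal S=\{\mu_0\}$, $\rho(s)=(1+s)^2$ and $\Phi=\Phi_G$.
- **Case (S):** $\rho$ is admissible, $\mathcal S=\{\mu:\mu(\rho)\le2\rho(0)\}$ and $\Phi=\Phi_{G,\rho}$.
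- **Case (W):** $\rho$ is admissible, $\mathcal S=\{\mu:W(\rho,\mu)\le2\rho(0)\}$ and $\Phi=\widetilde\Phi_{G,\rho}$.

Put $\theta=\theta_\rho$ and $\varphi=\sup_{\mu\in\mathcal S}\varphi_\mu$. Constants $c,C$ may change from line to line. They never depend on the time or on $\mu\in\mathcal S$. For nonnegative nondecreasing functions, write $F_1\preceq F_2$ if $F_1(t)\le F_2(Ct)+C$, and $F_1\approx F_2$ if this holds both ways. It suffices to check such relations for large $t$.

In all three cases (1.1) holds with $\beta=2$, and this gives
$$a\,\theta(t)\le\theta(Ca^3t),\qquad a\ge1. \tag{2.1}$$
Hence replacing $\theta$ by a comparable function does not change the class of $\theta+\psi$ under $\approx$. In case (0) we may replace it by $t^{1/3}$.

For $\mu\in\mathcal S$ and $r\ge1$,
$$\sum_g\mu(g)\min\{1,|g|^2/r^2\}\le C/\rho(r). \tag{2.2}$$
This is clear in case (0). In the other cases the left side equals $\int_0^r2sr^{-2}\mu\{|g|>s\}\,ds$, and $\mu\{|g|>s\}\le C/\rho(s)\le C(r/s)^\beta/\rho(r)$ with $\beta<2$.

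In cases (S) and (W), let $\mu$ be a symmetric probability measure whose relevant moment is at most $M\ge1$. Then $(1-M^{-1})\delta_e+M^{-1}\mu\in\mathcal S$, so
$$\varphi_\mu(t)\le\varphi(Mt). \tag{2.3}$$

**Lemma 2.1.** *If $G$ is amenable, then $\varphi(t)=o(t)$ and $\Phi\simeq e^{-\varphi}$. If $G$ is solvable, then $\varphi(t)=O(t/\log_{[d]}t)$ for some $d$.*

*Proof.* Let $\mathrm{Fol}(r)$ be the least size of a nonempty finite set $F$ with $\#(F\triangle Fs)\le\#F/r$ for all $s\in U$. Take a set $F$ realizing $\mathrm{Fol}(r^3)$. By (2.2),
$$\mathcal Q_\mu(\mathbf 1_F)\le r^{-2}+\mu\{|g|>r\}\le C/\rho(r).$$
Lemma A.1(2) gives $\varphi(t)\le Ct/\rho(r)+\log\mathrm{Fol}(r^3)$. Thus $\varphi(t)=o(t)$, and then $\Phi\simeq e^{-\varphi}$ by Lemma A.3.

For a solvable group, $\mathrm{Fol}$ is tower-bounded. Indeed, free solvable groups embed in iterated wreath products of free abelian groups [10]. These have tower-bounded Følner functions, and this property passes to finitely generated subgroups and to quotients [7]. Now take $r=\log_{[k]}t$ with $k$ large. $\square$

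### 2.2. Shrinking the support of an almost invariant function

**Theorem 2.2.** *Let $\mu$ be a finite symmetric measure and $r\ge1$ an integer. Let $f\ge0$ be nonzero and finitely supported, with $\|f-f_g\|\le\frac1{10}\|f\|$ for all $g\in B(r)$. Then there is $u\neq0$ such that*
$$\mathcal Q_\mu(u)\le200\,\mathcal Q_\mu(f),\qquad\#\operatorname{supp}u\le3e^{-vr/2}\,\#\operatorname{supp}f .$$

*Proof.* Assume $\|f\|=1$, and let $\pi$ be the probability measure $f^2$. Put $F=\operatorname{supp}f$, $N=\#F$ and $\lambda=\mathcal Q_\mu(f)$. Let $N'$ be the least size of the support of a function $u\ne0$ with $\mathcal Q_\mu(u)\le200\lambda$.

*Step 1. If $Y\subset F$ and $\pi(Y)\ge1/2$, then $\#Y\ge N'/8$.*

Take $u=(f-b)_+$ with $b^2=1/(8\#Y)$. Its norm on $Y$ is at least $\sqrt{1/2}-\sqrt{1/8}=\sqrt{1/8}$, so $\mathcal Q_\mu(u)\le8\lambda$. Its support has at most $b^{-2}=8\#Y$ points.

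*Step 2. There is a set $D$ with $\#D\le N^2/N'$ and $(\pi\otimes\pi)\{(x,y):xy^{-1}\in D\}\ge0.99$.*

For $\gamma\in G$ put $f^\gamma(x)=f(x)f(\gamma^{-1}x)$. Then $\|f^\gamma\|^2=(\pi\otimes\pi)\{xy^{-1}=\gamma\}$, and $\sum_\gamma\langle f^\gamma,(f^\gamma)_g\rangle=\langle f,f_g\rangle^2$. Therefore
$$\sum_\gamma\mathcal E_\mu(f^\gamma)=\sum_g\mu(g)\big(1-\langle f,f_g\rangle^2\big)\le2\lambda .$$
Let $D$ be the set of $\gamma$ with $f^\gamma\ne0$ and $\mathcal Q_\mu(f^\gamma)\le200\lambda$. The probability bound is Markov's inequality. The bound on $\#D$ follows from $\sum_\gamma\#\operatorname{supp}f^\gamma=\sum_\gamma\#(F\cap\gamma F)=N^2$.

*Step 3. Counting.*

Let $X$ be the set of $x\in F$ with $\pi\{y:xy^{-1}\in D\}\ge0.9$. By Step 2, $\pi(X)\ge0.9$. For $g\in B(r)$ we have $\|f^2-f_g^2\|_1\le0.2$, so $\pi\{y:yg\in X\}\ge0.7$.

Fix $x\in X$ and $g\in B(r)$. The set of $y\in F$ with $xy^{-1}\in D$ and $yg\in X$ has measure at least $0.6$. By Step 1 it has at least $N'/8$ points. Since $xg=(xy^{-1})(yg)$, there are at least $N'/8$ ways of writing
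$$xg=\gamma x',\qquad\gamma\in D,\ x'\in X .$$

Now fix $x_0\in X$. By iteration, each $w\in B(kr)$ admits at least $(N'/8)^k$ representations $x_0w=\gamma_1\cdots\gamma_kx'$ with $\gamma_i\in D$ and $x'\in X$. Hence
$$\#B(kr)\,(N'/8)^k\le N\,(N^2/N')^k .$$
Take $k$th roots and let $k\to\infty$. This gives $e^{vr}\le8(N/N')^2$. $\square$

**Proposition 2.3.** *Let $\mu$ be a finite symmetric measure, $t>0$ and $f=e^{-t\Delta_\mu/2}\delta_e$. If $r\ge1$ is an integer and $\|f-f_g\|\le\frac1{15}\|f\|$ for all $g\in B(r)$, then*
$$400\,t\,\varphi_\mu'(t)\ge vr/2-\log12 .$$

*Proof.* Put $p=\|f\|^2=e^{-\varphi_\mu(t)}$ and $\lambda=\varphi'_\mu(t)=\mathcal Q_\mu(f)$; see Lemma A.1. Since $\|f\|_1=1$, the truncation $f_1=(f-p/4)_+$ is supported on at most $4/p$ points. Since $f_1^2\ge f^2-pf/2$, we have $\|f_1\|^2\ge p/2$.

Thus Theorem 2.2 applies to $f_1$. It gives $u$ with
$$\mathcal Q_\mu(u)\le400\lambda,\qquad\#\operatorname{supp}u\le12e^{-vr/2}/p. \tag{2.4}$$
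By Lemma A.1(2), $\varphi_\mu(t)\le400t\lambda+\log12-vr/2+\varphi_\mu(t)$. $\square$

### 2.3. Application: the necessary conditions

**Theorem 2.4.** *If $G$ has exponential growth, then $\varphi+\theta\preceq\varphi$ in each of the three cases.*

*Proof.* Let $t$ be large, and let $r$ be the largest integer with $r\rho(r)\le t$. Then $\theta(t)\le2(r+1)$. Fix $\mu\in\mathcal S$. We first find a finite symmetric measure $\mu'\ge\mu$ such that, with $f=e^{-t\Delta_{\mu'}/2}\delta_e$ and $\lambda=\mathcal Q_{\mu'}(f)$,
$$\varphi_{\mu'}(t)\le\varphi(Ct),\qquad\|f-f_g\|^2\le C\rho(r)\lambda\|f\|^2\quad\text{for all }g\in B(r). \tag{2.5}$$

In case (0), take $\mu'=\mu_0$ and use the triangle inequality along a word for $g$.

In the other cases, take $\mu'=\mu+\nu/\rho(r)$, where $\nu$ maximizes $\varphi_{\mu+\nu/\rho(r)}(t)$ over the compact convex set of symmetric probability measures on $B(r)$. Adding an atom at $e$ to $\mu'/2$ gives a probability measure whose relevant moment is bounded by a constant. So the first part of (2.5) follows from (2.3).

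For $g\in B(r)$, let $\nu_g=(\delta_g+\delta_{g^{-1}})/2$. Differentiate at $\nu$ in the direction $\nu_g-\nu$. By (A.1) and maximality, $\mathcal E_{\nu_g}(f)\le\mathcal E_\nu(f)$. Therefore
$$\tfrac12\|f-f_g\|^2\le\mathcal E_\nu(f)\le\rho(r)\mathcal E_{\mu'}(f),$$
which completes the proof of (2.5).

If $C\rho(r)\lambda\ge15^{-2}$, then $t\lambda\ge cr$ by the choice of $r$. Otherwise Proposition 2.3 applies, and again $t\lambda\ge cr$, since $v>0$ and $r$ is large. By concavity and Lemma A.1(3),
$$\varphi(Ct)\ge\varphi_{\mu'}(t)\ge\varphi_{\mu'}(t/2)+t\lambda/2\ge\varphi_\mu(t/2)+c\,\theta(t).$$
Taking the supremum over $\mu$ gives $\varphi(2Ct)\ge\varphi(t)+c\,\theta(t)$ for large $t$. Iterate this $\lceil1/c\rceil$ times. $\square$

*Proof of necessity in Theorems 1.1 and 1.2.* Let $G$ be amenable of exponential growth. Let $\psi$ be the least concave majorant of $\varphi$. Thus $\psi(t)$ is the supremum of $a\varphi(t_1)+(1-a)\varphi(t_2)$ over all convex combinations $t=at_1+(1-a)t_2$.

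For $\mu_1,\mu_2\in\mathcal S$ and $\mu=(\mu_1+\mu_2)/2$, Lemma A.1 gives
$$a\varphi_{\mu_1}(t_1)+(1-a)\varphi_{\mu_2}(t_2)\le a\varphi_\mu(2t_1)+(1-a)\varphi_\mu(2t_2)\le\varphi_\mu(2t).$$
Hence $\varphi(t)\le\psi(t)\le\varphi(2t)\le 2t$, and Theorem 2.4 yields $\varphi\approx\theta+\psi$. By Lemma 2.1, $\Phi\simeq e^{-\theta-\psi}$ with $\psi\in\mathcal C$, and $\psi\in\mathcal C_{\rm sol}$ when $G$ is solvable.

A solvable group that is not of exponential growth is virtually nilpotent [12, 16]. In that case $\Phi_G(n)\simeq n^{-D/2}$ for an integer $D$. $\square$

*Proof of Theorem 1.3.* Put $f=\mu^{(n)}$, $p=\|f\|^2=\mu^{(2n)}(e)$ and $r=\lceil n^{1/3}\rceil$. The quantity to be bounded below is
$$\lambda=1-\mu^{(2n+2)}(e)/\mu^{(2n)}(e)=\mathcal Q_{\mu^{(2)}}(f).$$
The support of $\mu^{(2)}$ contains a finite generating set, so $\|f-f_g\|^2\le Cr^2\lambda\|f\|^2$ on $B(r)$.

We may assume that $r^2\lambda$ is smaller than a suitable constant. The truncation argument of Proposition 2.3 then gives $u$ satisfying (2.4) for the measure $\mu^{(2)}$, with $400\lambda\le1/2$. Convolution by $\mu^{(2)}$ is a nonnegative operator. As in Lemma A.1(2), Jensen's inequality gives
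$$p\ge(1-400\lambda)^n/\#\operatorname{supp}u .$$
Hence $800n\lambda\ge vr/2-\log12$, which proves the claim for large $n$. $\square$

## 3. Groups with prescribed expanding subgroups

For a finite group $K$ acting unitarily, $P_K$ denotes the orthogonal projection onto the invariant vectors. Subgroups of $G$ act on $\ell^2(G)$ by $f\mapsto f_g$. This section proves the following result.

**Theorem 3.1.** *Let $\Psi:[1,\infty)\to[0,\infty)$ be nondecreasing. There are a (locally finite)-by-cyclic group $G$ of exponential growth, an integer $Q\ge2$ and a constant $C$ with the following property. Put $m_k=Q^k$. For $k\ge1$ there are finite subgroups $K_1\subset K_2\subset\cdots$, finitely supported functions $u_k\ne0$, and symmetric probability measures $\nu_k$ on $B(Cm_k)$, such that:*

1. $\log\#K_k\ge\Psi(m_k)+m_k$ *and* $\log\#\operatorname{supp}u_k\le\Psi(m_k)+Cm_k$;
2. $\|u_k-(u_k)_g\|\le C|g|\,m_k^{-1}\|u_k\|$ *for all $g\in G$;*
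3. $I-P_{K_k}\le C\Delta_{\nu_k}$.

*If $\Psi$ is tower-bounded, then $G$ can be chosen solvable.*

### 3.1. An orbit lemma

Given a vector $\xi$ in a unitary representation and a finite set $X$ of group elements, put $\partial X=\max_{x\in X}\|x\xi-\xi\|$. Then $\partial(XY)\le\partial X+\partial Y$. For a subgroup $K$,
$$\|\xi-P_K\xi\|\le\partial K\le2\|\xi-P_K\xi\| .$$

**Lemma 3.2.** *In a finite group, let $V$ be an abelian subgroup normalized by a subgroup $H$, and let $B$ be a subgroup of $V$. Assume that every nontrivial character of $V$ is nontrivial on $hBh^{-1}$ for at least $1/8$ of the elements $h\in H$. Then $V\subset\langle H,B\rangle$, and*
$$\partial V\le6(2\partial H+\partial B)$$
*in every unitary representation of $\langle H,B\rangle$.*

*Proof.* No nontrivial character is trivial on all the conjugates $hBh^{-1}$, so these generate $V$. Decomposing $\xi$ according to the characters of $V$ gives
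$$\tfrac18\|\xi-P_V\xi\|^2\le\frac1{\#H}\sum_{h\in H}\|\xi-P_{hBh^{-1}}\xi\|^2\le(2\partial H+\partial B)^2.\qquad\square$$

### 3.2. Finite building blocks

A *type* of height $d$ consists of a number $\vartheta<1$ and finite vector spaces $A_1,\dots,A_{2d+2}$ over prime fields, with $A_1=A_2=\mathbb F_2$.

**Definition 3.3.** A *stack* of this type and of *width* $N$ is a chain of finite groups $\Gamma^0\subset\dots\subset\Gamma^d=\Gamma$ with the following structure.

The group $\Gamma^0$ is the direct product of $N$ dihedral groups of order 8. For $0\le u<N$, the $u$th factor is generated by involutions $\mathsf x_u,\mathsf y_u$, whose commutator $\mathsf z_u$ is central in $\Gamma^0$. We put $E^0=\langle\mathsf z_0,\dots,\mathsf z_{N-1}\rangle$.

For $1\le i\le d$, we have $\Gamma^i=E^i\rtimes\Gamma^{i-1}$, where $E^i$ is generated by two subgroups $V_{2i+1},V_{2i+2}$ normalized by $\Gamma^{i-1}$. For $s\in\{2i+1,2i+2\}$ we require:

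- **(a)** $V_s$ is a vector space over the same field as $A_s$, and some element of $E^{i-1}$ acts on it by a scalar different from 1.
- **(b)** There is a linear map $\iota_s:A_s\to V_s$ such that each nonzero linear form on $V_s$ is nonzero on $g\,\iota_s(A_s)g^{-1}$ for at least $1/4$ of the elements $g\in\Gamma^{i-1}$.
- **(c)** $\|P_{V_{2i+1}}P_{V_{2i+2}}\|\le\vartheta$ in every unitary representation of $E^i$ without nonzero invariant vectors.

The *weight* of the stack is $w=\sum_{i=0}^d\log\#E^i$.

Condition (c) follows from a lower bound on the Kazhdan constant of $E^i$ with respect to $V_{2i+1}\cup V_{2i+2}$, with $\vartheta$ depending only on that bound. Indeed, a unit vector $\xi$ fixed by $V_{2i+2}$ satisfies $\partial V_{2i+1}\le2(1-\|P_{V_{2i+1}}\xi\|^2)^{1/2}$.

Put $e_0(m)=m$ and $e_{i+1}(m)=2^{e_i(m)}$.

**Proposition 3.4.**

1. *There are a type of height 1 and a constant $C$ such that, for every $T\ge0$, some stack of this type has width 1 and weight in $[T,T+C]$.*
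2. *For each $d\ge1$ there are a type of height $d$ and a constant $C$ with the following property. If $m\ge1$ is an integer and $0\le T\le e_{d-1}(m)$, then some stack of this type has width at most $m$, derived length at most $2d+2$, and weight in $[T,T+C]$.*

*Proof of (1).* As in [4], we use quotients of $SL_3(\mathbb F_3[X])$. Let $E^1=SL_3(\mathbb F_3[X]/(X^n))$ with $n\ge2$. Realize $\Gamma^0$ as the signed permutation matrices in $GL_2(\mathbb F_3)$, acting on $E^1$ by conjugation through the upper left block. With $a,b$ running over $\mathbb F_3+\mathbb F_3X$, put
$$V_3=\{I+a\,e_{13}+b\,e_{23}\},\qquad V_4=\{I+a\,e_{31}+b\,e_{32}\}.$$

The element $\mathsf z_0$ acts on both spaces by $-1$, which gives (a). For (b), take $A_3=A_4=\mathbb F_3^4$ and let $\iota_3,\iota_4$ be isomorphisms.

The same matrices generate $SL_3(\mathbb F_3[X])$, by the commutator relations between elementary matrices. This group has property (T) [2] and maps onto $E^1$. So (c) holds uniformly in $n$. The weight is $8n\log3$ plus a constant, and it remains to choose $n$. $\square$

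*Proof of (2).* Choose primes $p_1=3,p_2,\dots$ with $p_{i+1}\equiv1\pmod{p_i}$. Put $b_0=2$ and $b_i=p_i^{\,b_{i-1}}$.

A *ladder* of length $N$ for a stack of height $i$ is a family of irreducible $\mathbb F_{p_{i+1}}\Gamma^i$-modules $W_1,\dots,W_N$, with $\dim W_n=b_i^n$, on all of which some element of $E^i$ acts by one and the same scalar different from 1. A stack of height 0 and width $N$ has the ladder $W_n=(\mathbb F_3^2)^{\otimes n}$, $n\le N$. Here the first $n$ dihedral factors act, and $\mathsf z_0$ acts by $-1$.

*Step 1. Adding a layer.*

Consider a stack of height $i-1$ with a ladder, and write $p=p_i$, $b=b_{i-1}$. Let $V\neq0$ be a direct sum of modules from the ladder, each used at most $b$ times. For each summand $W$, form the Heisenberg group $W\times W^*\times\mathbb F_p$ with product
$$(x,\eta,z)(x',\eta',z')=(x+x',\,\eta+\eta',\,z+z'+\eta(x')).$$
Let $E^i$ be the direct product of these groups, with the natural action of $\Gamma^{i-1}$. Put $V_{2i+1}=V$ and $V_{2i+2}=V^*$. If $V$ has $\ell$ summands, then
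$$\log\#E^i=(2\dim V+\ell)\log p. \tag{3.1}$$

Condition (a) is clear. Each element of $E^i$ is a product of six elements of $V\cup V^*$, so (c) holds with an absolute constant $\vartheta$.

We prove (b) for $V$ with $A_{2i+1}=\mathbb F_p^R$, $R=4b+8$. The proof for $V^*$ is identical. Choose the linear map $\iota:\mathbb F_p^R\to V$ uniformly at random.

Let $\chi\in V^*$ generate a submodule of dimension $u\ge1$. Pick $g_1,\dots,g_u\in\Gamma^{i-1}$ such that the forms $\chi\circ g_l$ are linearly independent. For each fixed $h\in\Gamma^{i-1}$, the $u$ events $\{\chi\circ g_lh\circ\iota=0\}$ are independent, each of probability $p^{-R}$. So at least half of them occur with probability at most $2^up^{-Ru/2}$.

Suppose that $\chi\circ g\circ\iota=0$ for more than $3/4$ of the elements $g$. Then, for at least half of the elements $h$, at least half of these events occur. By Markov's inequality, (b) fails for $\chi$ with probability at most $2\cdot2^up^{-Ru/2}$.

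By irreducibility, $\chi$ vanishes on all summands of dimension greater than $u$. The other summands have total dimension at most $2bu$. Hence (b) fails for some $\chi$ with probability at most
$$\sum_{u\ge1}2\cdot2^up^{(2b-R/2)u}\le2\sum_{u\ge1}8^{-u}<1 .$$
This produces a stack of height $i$, whose type does not depend on $V$. The derived length has increased by at most 2.

*Step 2. For $i\ge0$ and $1\le N\le e_i(m)$, there is a stack of height $i$, width at most $m$ and weight at most $C_iN$, with a ladder of length $N$.*

We have seen this for $i=0$. For $i\ge1$, write $p=p_i$, $b=b_{i-1}$, and let $N'$ be the least positive integer with $b^{N'}\ge N$. Then $N'\le\min\{N,e_{i-1}(m)\}$. Take the stack of height $i-1$ given by induction for $N'$, and apply Step 1 with
$$V=W_1\oplus\bigoplus_{n\le N'}W_n^{\oplus(b-1)}.$$
Since $\dim V=b^{N'+1}\le b^2N$, the weight is at most $C_iN$.

Let $1\le n\le N$. Writing $n-1$ in base $b$, we find a sum $Y$ of some of the summands that contains the first one and has dimension $bn$. Let $\zeta\in\mathbb F_{p_{i+1}}$ have multiplicative order $p$. On functions $F:Y\to\mathbb F_{p_{i+1}}$, let the Heisenberg factors belonging to $Y$ act by
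$$\big((x,\eta,z)F\big)(y)=\zeta^{\,\Sigma z+\eta(y-x)}F(y-x),$$
where $\Sigma z$ is the sum of their central coordinates. Let the other factors act trivially, and let $\Gamma^{i-1}$ act by permuting $Y$.

This defines a $\Gamma^i$-module of dimension $p^{bn}=b_i^n$. It is irreducible, because the multiplication operators separate the points of $Y$ and the translations act transitively. The central generator of the first Heisenberg factor acts by $\zeta$. These modules form the required ladder.

*Step 3. Adjusting the weight.*

Let $N$ be the least positive integer with $2^N\ge T$. Then $N\le e_{d-1}(m)$. Take the stack of height $d-1$ from Step 2, and put $b=b_{d-1}$.

For $1\le n<b^N$, write $n=\sum_la_lb^{l-1}$ in base $b$, and apply Step 1 with $V=\bigoplus_lW_l^{\oplus a_l}$. This module has dimension $bn$. Let $w_n$ be the weight of the resulting stack. The digit sum increases by at most 1 from $n$ to $n+1$. So (3.1) gives
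$$w_1\le CN\le T+C',\qquad w_{n+1}\le w_n+C',\qquad w_{b^N-1}\ge T .$$
Take the first $n$ with $w_n\ge T$. $\square$

### 3.3. The diagonal product: proof of Theorem 3.1

In general, use the type of Proposition 3.4(1). If $\Psi$ is tower-bounded, use instead the type of Proposition 3.4(2), with $d$ so large that $\Psi(m)\le e_{d-1}(m)$ for all integers $m\ge1$. Put
$$q=2d+2,\qquad Q=2q,\qquad m_j=Q^j,\qquad M_j=m_{j+1},\qquad A=A_1\times\dots\times A_q .$$
Write $\Psi_j=\Psi(m_j)$ for $j\ge1$, and $\Psi_0=0$. For each $j\ge1$, choose a stack $\Gamma_j$ of width $N_j\le m_j$ whose weight $w_j$ satisfies
$$0\le w_j-(\Psi_j-\Psi_{j-1})/M_j\le C. \tag{3.2}$$
Its subgroups are denoted by $\Gamma^i_j$, $E^i_j$ and $V_{j,s}$.

**Definition of $G$.** For $1\le s\le q$ and $y\in\mathbb Z/M_j\mathbb Z$, define a homomorphism $\iota_{j,s,y}:A_s\to\Gamma_j$. It is trivial except in the following cases, where $0\le u<N_j$.

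- If $s=1$ and $y=2m_j+u$, it sends the generator to $\mathsf x_u$.
- If $s=2$ and $y=5m_j-1-u$, it sends the generator to $\mathsf y_u$.
- If $s\ge3$ and $y=2sm_j$, it is the map $\iota_s$ of the stack.

Consider the group
$$\Big(\bigoplus_{\mathbb Z}A\ \times\ \prod_{j\ge1}\Gamma_j^{\,\mathbb Z/M_j\mathbb Z}\Big)\rtimes\langle\mathsf t\rangle,$$
where $\mathsf t$ has infinite order and shifts the indices in every factor. For $a\in A_s$ and $n\in\mathbb Z$, let $a[n]$ be the element whose first component is $a$ placed at site $n$, and whose $(j,l)$ coordinate is $\iota_{j,s,n-l}(a)$. Then $\mathsf t\,a[n]\,\mathsf t^{-1}=a[n+1]$.

Let $G$ be generated by $\mathsf t^{\pm1}$ and the elements $a[0]$. It maps onto $A\wr\mathbb Z$, so it has exponential growth. In the tower-bounded case, it is solvable of derived length at most $2d+3$.

For a fixed $s$, the elements $a[n]$ with $a\in A_s$ commute. Moreover, $\iota_{j,s,y}$ is trivial unless $y\in[2sm_j,(2s+1)m_j)$ modulo $M_j=2qm_j$. Consequently:

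(3.3) *If $a\in A_s$, $a'\in A_{s'}$, $s\ne s'$ and $|n-n'|<m_j$, then $a[n]$ and $a'[n']$ have disjoint supports in the $j$th factor.*

**The subgroups $K_k$.** Fix $k\ge1$. Put
$$B_s=\langle a[n]:a\in A_s,\ 0\le n<M_k\rangle\cong A_s^{M_k},\qquad K_k=\langle B_1,\dots,B_q\rangle .$$
Every element of $B_s$ has length at most $3M_k$.

By (3.3), the images of the $B_s$ commute in every factor with $j>k$. So the coordinates of an element of $K_k$ in these factors are determined by its first component. We may thus regard $K_k$ as a subgroup of the finite group
$$A^{M_k}\times\prod_{j\le k}\Gamma_j^{M_j}.$$
Any finite set of elements $a[n]$ lies in a conjugate of some $K_k$. Hence $G$ is (locally finite)-by-cyclic.

Put $H^i=\langle B_1,\dots,B_{2i+2}\rangle$, so that $H^d=K_k$. Also put $Z^i=\prod_{j\le k}(E^i_j)^{M_j}$.

**Lemma 3.5.** *For $0\le i\le d$, the group $H^i$ contains $Z^i$ and maps onto $\Gamma^i_j$ in each coordinate $(j,l)$ with $j\le k$. Its order is $\prod_{s\le2i+2}\#B_s\cdot\prod_{i'\le i}\#Z^{i'}$. In every unitary representation of $K_k$,*
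$$\partial H^i\le C\max_s\partial B_s,$$
*where $C$ depends only on the type.*

*Proof.* Consider first $i=0$. The assertion about coordinates holds because $[0,M_k)$ meets every residue class modulo $M_j$. Commutators of $B_1$ and $B_2$ lie in $Z^0$, which commutes with $H^0$.

Given $j\le k$, a residue $l$ and $0\le u<N_j$, choose $n,n'\in[0,M_j)$ with
$$n\equiv l+2m_j+u,\qquad n'\equiv l+5m_j-1-u\pmod{M_j}.$$
These congruences determine $2u$ modulo $M_j$, hence $u$, and then $l$. Let $a,a'$ generate $A_1,A_2$. In the $j$th factor, the commutator of $a[n]$ and $a'[n']$ is therefore $\mathsf z_u$ at $l$ and trivial elsewhere. By (3.3), it is trivial in all later factors. Induction on $j$ gives $Z^0\subset H^0$.

Thus $H^0=B_1B_2Z^0$, and it has the stated order. We apply Lemma 3.2 with $V=B_2Z^0$, $H=B_1$ and $B=B_2$. Let $\chi$ be a nontrivial character of $V$. If $\chi$ is trivial on $Z^0$, it is nontrivial on every conjugate of $B_2$. Otherwise $h\mapsto\chi([h,\cdot\,])$ is a nontrivial homomorphism from $B_1$ to the dual group of $B_2$. It takes the value $\chi^{-1}|_{B_2}$ on at most half of $B_1$. So the lemma applies and bounds $\partial H^0$.

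Now let $i\ge1$ and $s\in\{2i+1,2i+2\}$. The vector space
$$\mathbf V_s=A_s^{M_k}\times\prod_{j\le k}V_{j,s}^{M_j}$$
contains $B_s$ and is normalized by $H^{i-1}$. We check the hypothesis of Lemma 3.2. Let $\chi$ be a nonzero linear form on $\mathbf V_s$. If $\chi$ depends only on the first component, it is nonzero on every conjugate of $B_s$.

Otherwise, let $\chi_{j,l}$ be a nonzero component of $\chi$. Choose $n\in[0,M_k)$ with $n-l\equiv2sm_j\pmod{M_j}$. By (b) and the induction hypothesis, for at least $1/4$ of the elements $h\in H^{i-1}$ there is $a\in A_s$ with
$$\chi_{j,l}(h\,a[n]\,h^{-1})\ne0 .$$

By (a), some $z\in Z^{i-1}\subset H^{i-1}$ acts by a scalar different from 1 on the coordinate $(j,l)$ of $\mathbf V_s$, and trivially on all other coordinates. Replacing $h$ by $zh$ changes the value $\chi(h\,a[n]\,h^{-1})$. So at least one of the two values is nonzero. Hence $\chi$ is nonzero on $hB_sh^{-1}$ for at least $1/8$ of the elements $h$.

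By Lemma 3.2, $\mathbf V_s\subset H^i$ and $\partial\mathbf V_s\le C\max_{s'}\partial B_{s'}$. The two spaces $\mathbf V_s$ generate
$$\mathbf E=(A_{2i+1}\times A_{2i+2})^{M_k}\times Z^i,$$
and $H^i=\mathbf E\rtimes H^{i-1}$. This proves the algebraic assertions.

It remains to bound $\partial\mathbf E$. Let $P,P'$ be the projections associated with $\mathbf V_{2i+1},\mathbf V_{2i+2}$. The group $\mathbf E$ is a direct product of groups $A_{2i+1}\times A_{2i+2}$ and $E^i_j$, each of which satisfies (c). In a nontrivial irreducible representation of $\mathbf E$, the operator $PP'$ is a tensor product of contractions, at least one of which has norm at most $\vartheta$. Therefore
$$(1-\vartheta)\|\xi-P_{\mathbf E}\xi\|\le\|\xi-PP'\xi\|\le\partial\mathbf V_{2i+1}+\partial\mathbf V_{2i+2}.$$
This bounds $\partial\mathbf E$, and hence $\partial H^i$. $\square$

**End of the proof of Theorem 3.1.** By Lemma 3.5 and (3.2),
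$$\log\#K_k=M_k\log\#A+\sum_{j\le k}M_jw_j\in[\Psi_k+m_k,\ \Psi_k+Cm_k].$$

Let $\nu_k$ be the average of the uniform measures on $B_1,\dots,B_q$. Then $\mathcal E_{\nu_k}(\xi)=q^{-1}\sum_s\|\xi-P_{B_s}\xi\|^2$, and (3) follows from Lemma 3.5.

Define $u_k(h\mathsf t^n)=\min\{n,M_k-n\}$ for $h\in K_k$ and $0\le n\le M_k$, and $u_k=0$ elsewhere. Its support has at most $M_k\#K_k$ points, which completes (1). Since $\mathsf t^na[0]=a[n]\mathsf t^n$, the function $u_k$ is invariant under right translation by each $a[0]$. Finally, $\|u_k-(u_k)_{\mathsf t}\|^2=M_k\#K_k$ and $\|u_k\|^2\ge cM_k^3\#K_k$. This gives (2). $\square$

## 4. Applications: realizing a prescribed decay

### 4.1. Upper and lower bounds

Let $G$ be given by Theorem 3.1, and return to the three cases of Section 2.1. For $k\ge1$ put
$$\Psi_k=\Psi(m_k),\qquad \rho_k=\rho(m_k),\qquad\varepsilon_k(\mu)=\sum_g\mu(g)\min\{1,|g|^2/m_k^2\},$$
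and put $\Psi_0=0$. Note that $\rho_k\le\rho_{k+1}\le C\rho_k$.

Testing with $u_k$ in Lemma A.1(2) gives
$$\varphi_\mu(t)\le Ct\,\varepsilon_k(\mu)+\Psi_k+Cm_k,\qquad k\ge1. \tag{4.1}$$

**Lemma 4.1.** *Let $\sigma_1\ge\sigma_2\ge\dots\ge0$. If $\Delta_\mu\ge\sigma_k(I-P_{K_k})$ for all $k\ge1$, then*
$$\varphi_\mu(t)\ge\inf_{k\ge0}\{t\sigma_{k+1}+\Psi_k\}-1 .$$

*Proof.* By Lemma A.2, the spectral measure of $\Delta_\mu$ at $\delta_e$ gives mass at most $1/\#K_k\le e^{-\Psi_k-m_k}$ to $[0,\sigma_k)$. In particular, the intersection of these intervals has mass zero. Hence
$$e^{-\varphi_\mu(t)}\le e^{-t\sigma_1}+\sum_{k\ge1}e^{-t\sigma_{k+1}-\Psi_k-m_k}.$$
Since $\sum_{k\ge1}e^{-m_k}\le1$, the claim follows. $\square$

For a nonincreasing sequence $\sigma=(\sigma_k)$ in $[0,1]$ that tends to 0, set
$$\mu_\sigma=(1-\sigma_1)\delta_e+\sum_{k\ge1}(\sigma_k-\sigma_{k+1})\nu_k .$$
The groups $K_k$ increase, so Theorem 3.1(3) gives
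$$C\Delta_{\mu_\sigma}\ge\sigma_k(I-P_{K_k})\qquad\text{for all }k. \tag{4.2}$$

**Proposition 4.2.** *In cases (0) and (W),*
$$\inf_{k\ge1}\{ct/\rho_k+\Psi_k\}-C\ \le\ \varphi(t)\ \le\ \inf_{k\ge1}\{Ct/\rho_k+\Psi_k+Cm_k\}.$$

*Proof.* The upper bound follows from (4.1) and (2.2).

In case (0), $\Delta_{\nu_k}\le Cm_k^2\Delta_{\mu_0}$. So Lemma 4.1 applies to $\mu_0$ with $\sigma_k=c/\rho_k$.

In case (W), take $\sigma_k=1/\rho_k$. Since $\rho(|g|)\le C\rho_k$ on the support of $\nu_k$, the measure $\mu_\sigma$ has finite weak moment. Now use (4.2), Lemma 4.1 and (2.3). $\square$

### 4.2. Sufficiency in Theorems 1.1 and 1.2

The groups $\mathbb Z^D$ give the polynomial rates. Let $\psi\in\mathcal C$, and put $\omega=\theta+\psi$. This function is continuous, concave, nondecreasing, unbounded and sublinear, and $\omega(0)=0$. By Lemma 2.1, it suffices to choose $\Psi$ so that $\varphi\approx\omega$, with $\Psi$ tower-bounded when $\psi\in\mathcal C_{\rm sol}$.

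For $r\ge1$, let $s(r)$ be the least maximizer of $s\mapsto\omega(s)-s/\rho(r)$. The function $s(r)$ is nondecreasing and tends to infinity. Define
$$\Psi(r)=\begin{cases}\omega(s(r))-s(r)/\rho(r)&\text{in cases (0) and (W)},\\[2pt] \omega(s(r))&\text{in case (S)}.\end{cases}$$
Both functions are nonnegative and nondecreasing.

Suppose that $\psi\in\mathcal C_{\rm sol}$. Since $\theta(t)\le\sqrt t+t/\rho(\sqrt t)$, there is $d$ such that $\omega(t)\le Ct/\log_{[d]}t$ for $t\ge1$. The inequality $\omega(s(r))\ge s(r)/\rho(r)$ then forces $s(r)\le1$ or $\log_{[d]}s(r)\le C\rho(r)$. So $s(r)$ and $\Psi(r)$ are tower-bounded, as required.

Put $s_k=s(m_k)$ for $k\ge1$, and $s_0=0$. By concavity, for $k\ge1$,

(4.3) *the slopes of $\omega$ are at least $1/\rho_k$ on $[0,s_k]$, and at most $1/\rho_k$ on $[s_k,\infty)$.*

Let $t$ be large, and let $j\ge1$ satisfy $s_j<t\le s_{j+1}$. We claim that
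$$m_j\le\theta(t). \tag{4.4}$$
Indeed, let $r$ realize the minimum defining $\theta(t)$. Then
$$\frac{t-s_j}{\rho(r)}\le\theta(t)-\theta(s_j)\le\omega(t)-\omega(s_j)\le\frac{t-s_j}{\rho_j}.$$
Since $\rho$ is strictly increasing, $m_j\le r\le\theta(t)$.

By (2.1), $\omega+C\theta\preceq\omega$ for any constant $C$. So it is enough to prove, for large $t$, that
$$\omega(t)\le\varphi(Ct)+C\qquad\text{and}\qquad\varphi(ct)\le\omega(t)+Cm_j. \tag{4.5}$$

**Cases (0) and (W).** By the definition of $\Psi$, we have $\omega(t)\le\Psi_k+t/\rho_k$ for all $k\ge1$. By (4.3),
$$\omega(t)\ge\omega(s_j)+\frac{t-s_j}{\rho_{j+1}}\ge\Psi_j+\frac t{\rho_{j+1}}.$$
Both parts of (4.5) now follow from Proposition 4.2.

**Case (S), first inequality.** Here the measure depends on $t$. Put
$$\sigma_k=\frac{\omega(t)-\omega(t\wedge s_{k-1})}t,\qquad k\ge1 .$$
This sequence is nonincreasing and eventually zero, and $\sigma_1\le1$ for large $t$. It satisfies $t\sigma_{k+1}+\Psi_k\ge\omega(t)$ for all $k\ge0$.

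For $k\ge2$, (4.3) gives
$$\sigma_k-\sigma_{k+1}\le\frac{t\wedge s_k-t\wedge s_{k-1}}{t\,\rho_{k-1}}.$$
Therefore
$$\mu_\sigma(\rho)\le\rho(0)+C\sum_k\rho_k(\sigma_k-\sigma_{k+1})\le C',$$
with $C'$ independent of $t$. The first part of (4.5) follows from (4.2), Lemma 4.1 and (2.3).

**Case (S), second inequality.** Put $\kappa_1=\rho_1$ and $\kappa_k=\rho_k-\rho_{k-1}$ for $k\ge2$. For $x\ge0$, (1.1) gives
$$\sum_k\kappa_k\min\{1,x^2/m_k^2\}\le\rho(x)+C\rho(x)\sum_{m_k>x}(x/m_k)^{2-\beta}\le C\rho(x).$$
Hence
$$\sum_k\kappa_k\,\varepsilon_k(\mu)\le C\qquad\text{for all }\mu\in\mathcal S. \tag{4.6}$$

On the other hand, summation by parts and (4.3) give
$$\sum_{k=1}^j\kappa_k\big(\omega(t)-\Psi_k\big)=\sum_{k=1}^j\rho_k\big(\omega(t\wedge s_{k+1})-\omega(s_k)\big)\ge c\,(t-s_1).$$
So there is $c'>0$ such that, for large $t$ and each $\mu\in\mathcal S$, some $k\le j$ satisfies
$$c't\,\varepsilon_k(\mu)\le\omega(t)-\Psi_k .$$
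Using (4.1) with this $k$ proves the second part of (4.5). Theorems 1.1 and 1.2 are proved. $\square$

### 4.3. Strong and weak moments: proof of Theorem 1.4

Let $\rho(s)=(1+s)^\alpha$. Define $a_1=2$, $b_i=a_i^2$, $T_i=b_i^4$ and $a_{i+1}=T_i$. Put
$$\Psi(r)=\sum_iT_i\Big(\frac1{\rho(a_i)}-\frac1{\rho(r\wedge b_i)}\Big)_+ .$$
This function is nondecreasing and polynomially bounded, so Theorem 3.1 gives a solvable group $G$. Write $\varphi^{S}$ and $\varphi^{W}$ for the function $\varphi$ of $G$ in cases (S) and (W).

For large $i$ and all $r\ge1$, we have $\Psi(r)+2T_i/\rho(r)\ge\Psi(b_i)$. By Proposition 4.2,
$$\varphi^W(CT_i)\ge\Psi(b_i)-C .$$

Now consider the indices $k$ with $m_k\ge a_i$ and $\rho_k\le\rho(b_i)/2$. Each satisfies $\Psi_k\le\Psi(b_i)-T_i/(2\rho_k)$. Their number $n_i$ tends to infinity. Here $\kappa_k\ge c\rho_k$, so by (4.6) every measure $\mu$ in the class (S) satisfies $\varepsilon_k(\mu)\le C/(n_i\rho_k)$ for one of these indices. By (4.1), for each fixed $L$ and all large $i$,
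$$\varphi^S(LT_i)\le\Psi(b_i)-\frac{T_i}{4\rho(b_i)}+Cb_i .$$

Since $T_i/\rho(b_i)\ge b_i^2/4$, the difference $\varphi^W(CT_i)-\varphi^S(LT_i)$ tends to infinity for every $L$. Thus $\varphi^W\not\approx\varphi^S$, and Lemma 2.1 concludes the proof. $\square$

## Appendix: The von Neumann trace and the heat kernel

The facts in this appendix are standard; compare [3, 6, 13]. On the von Neumann algebra generated by the right translations, $\tau(T)=\langle T\delta_e,\delta_e\rangle$ is a faithful normal trace. We have $e^{-\varphi_\mu(t)}=\tau(e^{-t\Delta_\mu})$.

Let $f=e^{-t\Delta_\mu/2}\delta_e$, which is a probability density on $G$. For a self-adjoint element $S$ of the algebra, expanding the exponential and using the trace property gives
$$\frac d{d\epsilon}\Big|_{\epsilon=0}\tau\big(e^{-t(\Delta_\mu+\epsilon S)}\big)=-t\,\tau(Se^{-t\Delta_\mu})=-t\langle Sf,f\rangle. \tag{A.1}$$

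**Lemma A.1.** *Let $\mu$ be a finite symmetric measure.*

1. *The function $\varphi_\mu$ is concave and nondecreasing, $0\le\varphi_\mu(t)\le t\mu(G)$, and $\varphi'_\mu(t)=\mathcal Q_\mu(f)$.*
2. *For every finitely supported $u\ne0$, $\ \varphi_\mu(t)\le t\,\mathcal Q_\mu(u)+\log\#\operatorname{supp}u$.*
3. *If $\mu\le\mu'$, then $\varphi_\mu\le\varphi_{\mu'}$.*

*Proof.* The function $e^{-\varphi_\mu}$ is the Laplace transform of a probability measure on $[0,\infty)$ with mean at most $\mu(G)$. This gives (1).

The kernel of $e^{-t\Delta_\mu}$ is bounded by its value on the diagonal. So Jensen's inequality gives
$$e^{-t\mathcal Q_\mu(u)}\|u\|^2\le\langle e^{-t\Delta_\mu}u,u\rangle\le e^{-\varphi_\mu(t)}\|u\|_1^2,$$
and (2) follows from the Cauchy–Schwarz inequality.

For (3), apply (A.1) along the segment from $\mu$ to $\mu'$. $\square$

**Lemma A.2.** *If $K$ is a finite subgroup and $\Delta_\mu\ge\sigma(I-P_K)$, then $\tau(\mathbf 1_{[0,\sigma)}(\Delta_\mu))\le1/\#K$.*

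*Proof.* A nonzero vector $\xi$ in the range of this spectral projection has $\mathcal Q_\mu(\xi)<\sigma$, so $P_K\xi\ne0$. Thus $P_K$ is injective on that range. By polar decomposition, the spectral projection is equivalent to a subprojection of $P_K$. Finally, $\tau(P_K)=1/\#K$. $\square$

**Lemma A.3.** *There is an absolute constant $c>0$ such that, for every symmetric probability measure $\mu$ and all $n\ge1$,*
$$c\,\mu^{(2n)}(e)\le e^{-\varphi_\mu(n)},\qquad e^{-\varphi_\mu(4n)}\le\mu^{(2n)}(e)+e^{-2n}.$$

*Proof.* The number $e^{-\varphi_\mu(n)}$ is the expectation of $\mu^{(X)}(e)$, where $X$ is Poisson of mean $n$. With probability bounded below, $X$ is even and at most $2n$. On that event $\mu^{(X)}(e)\ge\mu^{(2n)}(e)$. The second bound follows from the spectral theorem and the inequality $e^{-4n(1-x)}\le x^{2n}+e^{-2n}$ on $[-1,1]$. $\square$
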